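# Open books in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the closed oriented 4-manifolds that admit open book decompositions, and we determine the complete stable obstruction. It follows that the Winkelnkemper–Quinn existence theorem fails in dimension four, in two independent ways. It fails smoothly for simply connected manifolds. For general fundamental groups it fails even up to homotopy equivalence and after arbitrary connected sums. We also disprove Kotschick's conjecture that positive simplicial volume of a 4-manifold is always detected by the signature of a fibre bundle.

## 1. Introduction

Manifolds are smooth, compact and oriented. Let $f$ be an orientation-preserving diffeomorphism of $P$ that is the identity near $\partial P$. Write $T(f)$ for its mapping torus, and put
$$\mathrm{Ob}(P,f)=T(f)\cup(\partial P\times D^2).$$
A closed manifold *is an open book* if it is diffeomorphic to some $\mathrm{Ob}(P,f)$. We call $P$ the page and $\partial P$ the binding. The binding may be empty.

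### Known results

Every closed manifold of odd dimension is an open book. In even dimensions $\ge 6$, Winkelnkemper [Wi] and Quinn [Q] proved that $M$ is an open book if and only if an invariant $i(M)$, in a Witt group of $\mathbb Z[\pi_1M]$, vanishes. For simply connected $M$ this invariant is the signature $\sigma(M)$. In dimension four, $i(M)=0$ is still necessary. The main open question was whether it is sufficient.

Kastenholz [Ka], building on Bucher–Neofytidis [BN], proved that 4-dimensional open books have simplicial volume $\|M\|=0$. He deduced that Quinn's condition is insufficient. That deduction used a claim of Ranicki about doubles, which Kotschick [Ko] refuted, and the question is recorded as open in [Ko, §4].

Kotschick obstructed open books by signatures of fibre bundles. Manin–Tshishiku–Weinberger [MTW] used twisted signatures to exclude all closed locally symmetric spaces of noncompact type with $\chi\neq0$. Kotschick also conjectured that every closed 4-manifold $M$ with $\|M\|>0$ is the base of a bundle $F\to E\to M$ with $\sigma(E)\ne\sigma(F)\sigma(M)$.

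### New results

A *circle surgery* replaces $S^1\times D^3$ by $D^2\times S^2$, with either framing. Call a 4-dimensional open book *elementary* if its page is connected and irreducible, and every boundary component of the page is incompressible and of positive genus. Write $\mathrm{Yam}$ for the Yamabe invariant.

**Theorem A.** *A closed connected 4-manifold is an open book if and only if it can be built from elementary open books by connected sums and circle surgeries. Every elementary open book carries an F-structure. Every 4-dimensional open book has $\mathrm{Yam}\ge0$.*

**Theorem B.**
1. *A 4-dimensional open book with $b^+>1$ and $\chi>0$ has vanishing Seiberg–Witten invariants.*
2. *A closed symplectic 4-manifold with $\chi>0$ is an open book if and only if it is diffeomorphic to $S^2\times S^2$ or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$.*
3. *A compact complex surface with $\chi\ne0$ is an open book if and only if it is a $\mathbb{CP}^1$-bundle over a curve.*

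There are simply connected surfaces of general type with signature zero [MT]. So **the Winkelnkemper–Quinn theorem is false in dimension four, even for simply connected manifolds.** By Baykur's examples [Ba], the open book $\#_3(S^2\times S^2)$ has infinitely many smooth structures that are not open books.

These simply connected examples become open books after stabilization. In general a second obstruction remains. For a group $G$, let $\mathcal T(G)\subset H_4(G;\mathbb Z)$ be the subgroup generated by the classes $\varphi_*[T]$, where $T$ is a closed 4-dimensional mapping torus and $\varphi\colon T\to BG$.

**Theorem C.** *Let $M$ be a closed connected 4-manifold, let $\pi=\pi_1M$, and let $c\colon M\to B\pi$ be the classifying map.*
1. *$M\#k(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$ is an open book for some $k$ if and only if $\sigma(M)=0$ and $c_*[M]\in\mathcal T(\pi)$.*
2. *$\mathcal T(G)=0$ for every torsion-free word-hyperbolic group $G$.*
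3. *If $M$ is aspherical and receives a map of nonzero degree from an open book, then all its $L^2$-Betti numbers vanish. In particular $\chi(M)=0$.*

Lawande–Saha [LS, §3] had obtained $\chi=0$ for aspherical 4-dimensional open books conditionally on a conjecture of Gromov.

**Theorem D.** *There is a closed 4-manifold $X$ with the following properties.*
1. *$i(X)=0$, $\|X\|=0$, and $X\times\mathbb{CP}^2$ is an open book.*
2. *No closed 4-manifold with a degree one map to $X$ is an open book. In particular, no connected sum $X\#L$ is homotopy equivalent to an open book.*

This establishes the insufficiency asserted in [Ka], with a different example and a different obstruction.

**Theorem E.** *Let $D$ be the double of the compact core of a torsion-free Hilbert modular surface. Then $D$ is aspherical and $\|D\|>0$, but $\sigma(E)=0=\sigma(F)\sigma(D)$ for every bundle $F\to E\to D$ of closed oriented manifolds. Thus Kotschick's conjecture is false.*

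We do not decide whether $\|M\|>0$ forces $i(M)\neq0$.

The cobordism in Lemma 2.2 is Oertel's 4-dimensional compression body [Oe]. The use of small open covers in §5 goes back to Gromov [Gr]; see [BCMM] for closed mapping tori. Constructions of 4-dimensional open books are studied in [Hs], and a study of stable existence was announced in [KS]. We use geometrization of 3-manifolds throughout.

## 2. Reduction to elementary open books

**Lemma 2.1.** *The class of connected 4-dimensional open books is closed under connected sum and circle surgery.*

*Proof.* First let $M=\mathrm{Ob}(P,f)$ have nonempty binding. Every embedded circle in $M$ is isotopic to a section of $T(f)\to S^1$. Indeed, push the circle off the binding. Add meridians of the binding, which are null-homotopic in $M$, until it has degree one over $S^1$. By homotopy lifting it is now homotopic to a section, and homotopic circles in a 4-manifold are isotopic.

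A section has a fibrewise tubular neighbourhood $S^1\times D^3$ realizing either framing. Replacing this by $D^2\times S^2$ gives an open book with page $P\setminus\operatorname{int}D^3$. So circle surgery on $M$ gives an open book. Connected sums of open books with nonempty bindings are obtained by boundary connected sum of the pages.

It remains to give a closed connected mapping torus $T$ an open book with nonempty binding. We may take its fibre connected. Apply the first paragraph to the circle $S^1\times\mathrm{pt}$ in $S^1\times S^3=\mathrm{Ob}(S^1\times D^2,\mathrm{id})$. We obtain a section whose exterior is $S^1\times D^3$. Glue this exterior fibrewise to the exterior of a section of $T$. The result is an open book with binding $T^2$. It is diffeomorphic to $T$, because every diffeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$. ∎

A diffeomorphism of a reducible 3-manifold need not preserve any system of reducing spheres. It does, however, extend over the cobordism that such a system defines.

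**Lemma 2.2.** *Let $P$ be a 3-manifold without boundary spheres, with monodromy $f$. There is a cobordism $V$ from $P$ to a possibly empty manifold $P'$ with irreducible components, such that:*

- *$V$ is obtained from $P\times[0,1]$ by attaching 3- and 4-handles;*
- *$f$ extends to a diffeomorphism $F$ of $V$ that is the identity near $\partial P\times[0,1]$.*

*Proof.* For a finite system $S$ of disjoint spheres in $P$, let $P_S$ be the result of cutting along $S$ and capping with balls. Call $S$ *complete* if all components of $P_S$ are irreducible. Complete systems exist by prime decomposition. For complete $S$, form $V_S$ by attaching 3-handles to $P\times[0,1]$ along $S\times1$, and then a 4-handle to each $S^3$ component of $P_S$.

We claim that $V_S$ is independent of $S$, up to diffeomorphism relative to $P\times0\cup\partial P\times[0,1]$.

Suppose first that we add a disjoint sphere to a complete system $S$. The new sphere bounds a ball in $P_S$. So the larger system is complete, and the new 3-handle cancels a 4-handle. This proves the claim for nested systems, and hence for disjoint ones.

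Now let $S$ and $S'$ be complete and transverse, with $S\cap S'\neq\emptyset$. Choose an innermost disc in $S'$, with boundary on a sphere $\Sigma$ of $S$. Surger $\Sigma$ along this disc to get spheres $\Sigma_1,\Sigma_2$, and push them off $S$. The spheres $\Sigma,\Sigma_1,\Sigma_2$ cobound a three-holed $S^3$. Deleting $\Sigma$ from the complete system $S\cup\Sigma_1\cup\Sigma_2$ therefore only forms a connected sum with $S^3$, and leaves a complete system. This system gives the same cobordism as $S$, and it meets $S'$ in fewer circles. The claim follows by induction.

Finally, $f\times\mathrm{id}$ extends to a diffeomorphism $V_S\to V_{f(S)}$. Compose it with the identification $V_{f(S)}\cong V_S$. ∎

**Proof of the first assertion of Theorem A.** Let $\mathcal E$ be the class of closed 4-manifolds whose components can be built from elementary open books by connected sums and circle surgeries. By Lemma 2.1, its members are open books.

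The manifold $S^1\times S^3$ is elementary, and $S^4$ is obtained from it by circle surgery. So $\mathcal E$ is closed under adding $S^4$ components and under oriented 0-surgeries. We show in three steps that every $\mathrm{Ob}(P,f)$ lies in $\mathcal E$. When a page is disconnected, we treat each component of the open book separately, using a first return map.

*Step 1: boundary spheres.* Fill the boundary spheres of $P$ with balls, and extend $f$ by the identity. Then $\mathrm{Ob}(P,f)$ is obtained from the new open book by surgery on the circles swept out by the centres of the balls. So we may assume that $P$ has no boundary spheres.

*Step 2: reducing spheres.* Take $V$ and $F$ from Lemma 2.2. Then
$$W=T(F)\cup(\partial P\times[0,1]\times D^2)$$
is a 5-dimensional cobordism from $\mathrm{Ob}(P,f)$ to $\mathrm{Ob}(P',F|_{P'})$.

Build $W$ from a collar of $\mathrm{Ob}(P,f)$ by adding first $V\times[0,\frac12]$ and then $V\times[\frac12,1]$. Each $k$-handle of $V$ contributes a $k$-handle in the first stage and a $(k+1)$-handle in the second. So $W$ has only handles of index 3, 4 and 5. Read from the other end, these have index 2, 1 and 0. Hence $\mathrm{Ob}(P,f)$ is obtained from $\mathrm{Ob}(P',F|_{P'})$ by adding 4-spheres and performing 0-surgeries and circle surgeries. We may therefore assume that $P$ is irreducible.

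*Step 3: compressing discs.* Let $\Delta$ be a compressing disc for $\partial P$. The discs $\Delta$ and $f(\Delta)$ agree near their boundary, so by irreducibility they are isotopic relative to it. Using Smale's theorem on diffeomorphisms of the disc, isotope $f$ to be the identity near $\Delta$.

Then $\Delta\times S^1\cup\partial\Delta\times D^2$ is a 3-sphere in $\mathrm{Ob}(P,f)$. Cutting along it and capping with 4-balls gives the open book whose page is $P$ cut along $\Delta$. The reverse operation is a 0-surgery.

After finitely many compressions, every component of the page is a ball or the page of an elementary open book. Step 1 replaces a ball by the elementary page $S^3$. ∎

## 3. Geometry of elementary open books

We use F-structures in the sense of Paternain–Petean [PP]. An F-structure consists of a finite open cover and, on a finite Galois cover of each open set, an action of a positive-dimensional torus with finite kernel, normalized by the deck group. Overlaps must be invariant, and the lifted actions must commute over them. Fixed points are allowed.

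**Proposition 3.1.** *Let $N=\mathrm{Ob}(P,f)$ be elementary.*

(a) *$N$ has an F-structure.*

(b) *There is a map $q$ from $N$ to a compact polyhedron of dimension at most 3 such that each point preimage has an open neighbourhood with virtually polycyclic fundamental group.*

We first treat binding components of higher genus.

**Lemma 3.2.** *Let $Q$ be a connected irreducible 3-manifold with incompressible boundary, in which every incompressible torus is boundary-parallel. Suppose that the union $\partial_hQ$ of its boundary components of genus $\ge2$ is nonempty. Then a diffeomorphism $g$ of $Q$ that is the identity near $\partial_hQ$ is isotopic to the identity relative to $\partial_hQ$.*

*Proof.* To each component of $\partial_hQ$ glue a compact hyperbolic manifold with connected totally geodesic boundary. These caps contain no essential annuli or tori. So the resulting manifold $Q^+$ is Haken and atoroidal. It is not Seifert fibred, since the caps are not interval bundles. Hence it is hyperbolic of finite volume.

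Extend $g$ by the identity, and fix $x\in\partial_hQ$. By Mostow–Prasad rigidity, $g_*$ acts on $\pi_1(Q^+,x)$ as conjugation by an isometry. This isometry centralizes the group of a cap, so it is trivial. Thus $g_*$ is the identity on $\pi_1(Q,x)$.

Let $S$ be another component of $\partial Q$. If $S$ is a torus, then $g(S)=S$, because distinct cusps have nonconjugate groups. So in all cases we may assume that $g$ fixes a point $x'\in S$. Choose a path $\delta$ from $x$ to $x'$, and use it to view $\pi_1S$ inside $\pi_1(Q,x)$. Put $u=g(\delta)\delta^{-1}$. Since $g_*=\mathrm{id}$, we have
$$\gamma=u\,(g|_S)_*(\gamma)\,u^{-1}\qquad\text{for all }\gamma\in\pi_1S.$$

If $S\subset\partial_hQ$, then $u$ centralizes a nonelementary group, so $u=1$. If $S$ is a torus, then $u\in\pi_1S$, because cusp groups are self-normalizing. Hence $(g|_S)_*=\mathrm{id}$, and an isotopy supported near $S$ arranges both $g|_S=\mathrm{id}$ and $u=1$.

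Since $Q$ is aspherical, $g$ is now homotopic to the identity relative to $\partial Q$. Waldhausen's theorem [Wa, Theorem 7.1] gives an isotopy relative to $\partial Q$. ∎

**Proof of Proposition 3.1.** There are two sources of circle actions on a mapping torus.

- If the monodromy is periodic, the suspension flow is a circle action.
- If the monodromy preserves a Seifert fibration, the mapping torus is Seifert fibred by circles. Choose a metric, and traverse the regular fibres at constant speed in unit time. This defines a circle action on the double cover that orients the fibres. The deck involution reverses it.

In both cases the space of orbits is a 3-dimensional polyhedron, and every orbit has a neighbourhood with cyclic fundamental group.

*Special pages.* If $P$ is closed and spherical or hyperbolic, then $f$ is isotopic to an isometry [Mc, GMT]. Every component of a compact Lie group contains an element of finite order, so we may take $f$ periodic. If $P$ is closed and Seifert fibred, but neither spherical nor flat, we may take $f$ fibre-preserving [Ja, Sc, BO]. In these cases the circle action proves (a), and the orbit map proves (b).

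In the next three cases $\pi_1N$ is virtually polycyclic, so $q$ can be constant.

- If $P$ is closed and flat, we may take $f$ affine, by Bieberbach and [Wa]. Cover $N$ by two sets $P\times(\text{interval})$, and let $T^3$ act by translations on their canonical torus covers.
- If $P$ is a torus bundle with Anosov monodromy, we may take $f$ to preserve its unique fibration. Then $N$ is a $T^2$-bundle over a surface. Its structure group reduces to the affine group, and local fibrewise translations give (a).
- If $P=T^2\times[0,1]$, we may take $f(x,s)=(x+b(s),s)$, since these twists represent all mapping classes relative to the boundary. Then $T^2$ acts on $N$.

*All other pages.* Take the minimal JSJ family of tori, which is unique up to isotopy [Ha, Theorem 1.9]. Choose disjoint collars $T^2\times[0,1]$ of these tori and of the boundary tori. Isotope $f$ relative to $\partial P$ so that it permutes the collars and the complementary pieces. Normalize the first return map on one piece $Q$ in each orbit, as follows.

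- If $Q$ has a boundary component of genus $\ge2$, make it the identity, by Lemma 3.2.
- If $Q$ is hyperbolic of finite volume, make it a periodic isometry, by rigidity and [Wa].
- If $Q$ is Seifert fibred, make it fibre-preserving [Ja, Theorem VI.18]. Also make it affine on the boundary tori, for affine structures in which the fibres are straight. (The twisted interval bundle over the Klein bottle has two fibrations, and each is preserved up to isotopy.)

Absorb these isotopies in the collars. Let $N_Q$ be the mapping torus of the first return map on $Q$, together with $\partial_hQ\times D^2$ in the first case. Each $N_Q$ has a circle action, possibly on a double cover. In the first case the action extends over $\partial_hQ\times D^2$ by rotating $D^2$.

The boundary tori of the pieces now carry affine structures preserved by $f$. On one collar $C$ in each orbit, choose product coordinates compatible with the affine structures at both ends. After an isotopy relative to the ends, the first return map is
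$$(x,s)\mapsto(Ax+b(s),\,s)\quad\text{or}\quad(x,s)\mapsto(Ax+b(s),\,1-s),$$
where $A\in GL_2(\mathbb Z)$ and $b$ is constant near the ends.

The matrix $A$ has finite order. This is clear if $C$ meets $\partial P$ or a piece with periodic return map. Otherwise both adjacent pieces are Seifert fibred. Their fibre slopes differ by minimality, and $A^2$ preserves both, so $A^4=1$.

Consequently $T^2$ acts by translations on a finite cyclic cover of the mapping torus $N_C$ of this return map. For a boundary collar we have $A=1$. In that case we include $T^2\times D^2$ in $N_C$, and the action extends over it.

Enlarge each $N_Q$ slightly into the adjacent collars. There its circle action is either the suspension flow or a circle of translations. (In the Seifert case, choose the metric translation-invariant there.) Both commute with the $T^2$-action, and the overlaps are invariant. This proves (a).

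For (b), collapse each circle orbit in each $N_Q$ to a point, and collapse each $N_C$ to a point. The groups $\pi_1N_C$ are polycyclic. ∎

**End of the proof of Theorem A.** A closed manifold of dimension at least 3 with an F-structure has $\mathrm{Yam}\ge0$ [PP, §7]. This inequality is preserved by connected sums and by surgeries of codimension at least 3 [PY, ADH]. ∎

## 4. Proof of Theorem B

We use the standard curvature estimate; see [Le]. Suppose that the unperturbed Seiberg–Witten equations for a spin$^c$ structure with first Chern class $c_1$ are solvable for every metric. Then every metric satisfies
$$\int_M s_-^2\ \ge\ 32\pi^2(c_1^+)^2\ \ge\ 32\pi^2c_1^2,$$
where $s_-$ is the negative part of the scalar curvature. If $c_1^2>0$, applying this to Yamabe metrics gives $\mathrm{Yam}(M)<0$. By Theorem A, this cannot happen for an open book. Recall also that open books have $\sigma=0$.

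(1) A basic class would satisfy $c_1^2\ge2\chi+3\sigma=2\chi>0$.

(2) Let $(M,\omega)$ be a symplectic open book with $\chi>0$. Its canonical class $K$ satisfies $K^2=2\chi>0$. By Taubes' theorem [Ta] and (1), $b^+=1$, and hence $b^-=1$. Since $1-b_1+b^+$ is even and $\chi=4-2b_1>0$, we have $b_1=0$.

The classes $K$ and $[\omega]$ both have positive square, so $K\cdot\omega\ne0$. If $K\cdot\omega>0$, they lie in the same component of the positive cone. For every metric, the zero perturbation then lies in Taubes' chamber, where the invariant is $\pm1$. This contradicts the estimate. So $K\cdot\omega<0$, and $M$ is rational or ruled by Liu's theorem [Liu]. As $b_1=0$ and $b_2=2$, it is one of the two stated manifolds.

(3) Surfaces of general type have $\mathrm{Yam}<0$ [Le], so they are not open books. Consider a minimal surface that is not of general type, not $\mathbb{CP}^2$, and not a $\mathbb{CP}^1$-bundle. By the Enriques–Kodaira classification, either it has $2\chi+3\sigma=0$ and $\chi\ge0$, or it is of class VII and has $\chi=b_2=-\sigma$. In both cases $\sigma\le0$, with equality only if $\chi=0$. Blowing up lowers $\sigma$, and the one-point blow-up of $\mathbb{CP}^2$ is a $\mathbb{CP}^1$-bundle. This proves necessity.

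For sufficiency in (2) and (3), note that an oriented $S^2$-bundle over a surface of genus $g$ bounds a $D^3$-bundle. The handle decomposition of that $D^3$-bundle exhibits its boundary as one circle surgery on $\#_{2g}(S^1\times S^3)$. So it is an open book. ∎

## 5. Proof of Theorem C

### Part (1)

Every open book receives a degree one map from a closed mapping torus. To see this when $\partial P\neq\emptyset$, view $\mathrm{Ob}(P,f)$ as $T(f)$ with each circle $\{b\}\times S^1$, $b\in\partial P$, collapsed. The mapping torus of $f\cup\mathrm{id}$ on the double of $P$ is $T(f)\cup(\overline P\times S^1)$. Map $T(f)$ by the collapse, and project $\overline P\times S^1$ onto one page.

Stabilization changes neither $\sigma(M)$ nor $c_*[M]$, so the two conditions are necessary.

Conversely, assume both conditions. Represent $c_*[M]$ by a map to $B\pi$ from a connected sum of mapping tori. Add copies of $S^1\times S^3$, each mapped through its circle factor, to make the map surjective on $\pi_1$. Since $\pi$ is finitely presented, finitely many circle surgeries then make it an isomorphism. By Lemma 2.1 the result $N$ is an open book. It represents the same element as $M$ in
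$$\Omega_4^{SO}(B\pi)\cong\mathbb Z\oplus H_4(\pi;\mathbb Z).$$

Add $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ to both $M$ and $N$. Both now have normal 1-type $BSO\times B\pi$. By Kreck's stable classification [Kr, Theorem C], they become diffeomorphic after adding copies of $S^2\times S^2$ to each. Finally,
$$(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\#(S^2\times S^2)\cong2(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2),$$
and the stabilizations of $N$ are open books. ∎

### A vanishing theorem

For a group $G$, let $\mathbf E$ be its classifying space for the family of virtually polycyclic subgroups. This is a contractible $G$-CW complex with stabilizers in that family. Every $G$-CW complex with such stabilizers has a $G$-map to $\mathbf E$, unique up to $G$-homotopy. In particular there is a canonical map $BG\to\mathbf E/G$.

**Proposition 5.1.** *If $M$ is a 4-dimensional open book and $\varphi\colon M\to BG$ is any map, then $\varphi_*[M]$ maps to zero in $H_4(\mathbf E/G;\mathbb Z)$.*

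*Proof.* Suppose $M$ arises by a connected sum or a circle surgery. The trace of this operation is obtained from $M\times[0,1]$ by attaching a handle of index at least 3, so $\varphi$ extends over it. By Theorem A we may therefore assume that $M$ is elementary.

Take $q$ from Proposition 3.1(b). Pull back a sufficiently fine open cover of multiplicity at most 4, and pass to components. Since $q$ is a closed map, we get a finite cover of $M$ of multiplicity at most 4 by connected open sets whose fundamental groups have virtually polycyclic image in $G$.

Let $\widehat M\to M$ be the principal $G$-cover induced by $\varphi$. Cover $\widehat M$ by the components of the preimages of these sets. The nerve $R$ is a $G$-complex of dimension at most 3 with virtually polycyclic stabilizers. An element preserving a simplex fixes its vertices, because distinct components over the same open set are disjoint.

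A lifted partition of unity gives a $G$-map $\widehat M\to R$, and there is a $G$-map $R\to\mathbf E$. By uniqueness, $M\to BG\to\mathbf E/G$ factors up to homotopy through the complex $R/G$, which has dimension at most 3. ∎

### Part (2)

Virtually polycyclic subgroups of a torsion-free hyperbolic group are cyclic. Every nontrivial cyclic subgroup lies in a unique maximal one, which is self-normalizing. By [LW, Corollary 2.11], a model of $\mathbf E/G$ is obtained from $BG$ by coning off one circle for each conjugacy class of maximal cyclic subgroups. So $H_4(BG;\mathbb Z)\to H_4(\mathbf E/G;\mathbb Z)$ is an isomorphism. Now apply Proposition 5.1. ∎

### Part (3)

Put $G=\pi_1M$, so that $M\simeq BG$. Let $\mathcal U$ be the algebra of operators affiliated with the von Neumann algebra of $G$. It is a von Neumann regular $*$-ring, and the $L^2$-Betti numbers of $M$ are the dimensions of the modules $H_p(M;\mathcal U)$ [Lü, Chapter 8].

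The pairing $(x,y)\mapsto x^*y$ on $\mathcal U$ is invariant under left multiplication by $G$. Together with the cup product and evaluation on $[M]$, it gives a pairing
$$H^p(M;\mathcal U)\times H^{4-p}(M;\mathcal U)\longrightarrow\mathcal U.\tag{$*$}$$
This pairing is nondegenerate. That follows from Poincaré duality, because finite free chain complexes over a von Neumann regular ring split. We show that it is also zero.

If $h\in G$ has infinite order, then $1-h$ is invertible in $\mathcal U$, so $H^*(\langle h\rangle;\mathcal U)=0$. An infinite virtually polycyclic subgroup $H\subset G$ has a subnormal infinite cyclic subgroup. The Hochschild–Serre spectral sequence therefore gives $H^*(H;\mathcal U)=0$.

Let $\mathbf E^\infty\subset\mathbf E$ be the subcomplex of points with infinite stabilizer, and write $H_G^*$ for Borel cohomology. The isotropy spectral sequence gives $H_G^*(\mathbf E^\infty;\mathcal U)=0$. Hence
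$$H^*(G;\mathcal U)=H^*_G(\mathbf E,\mathbf E^\infty;\mathcal U).$$
Write $\mathcal U_0$ for $\mathcal U$ with the trivial action. Every cup product in $(*)$ comes from
$$H^4_G(\mathbf E,\mathbf E^\infty;\mathcal U_0)=H^4(\mathbf E/G,\mathbf E^\infty/G;\mathcal U_0).$$
This equality holds because the remaining stabilizers are finite and $\mathcal U_0$ is a rational vector space. By Proposition 5.1, the image of $[M]$ in $H_4(\mathbf E/G;\mathbb Z)$ is torsion. So $(*)$ is zero.

It follows that $H^*(M;\mathcal U)=0$, and by duality $H_*(M;\mathcal U)=0$. All $L^2$-Betti numbers vanish, and so does their alternating sum $\chi(M)$. ∎

## 6. Proof of Theorem D

Besides Quinn's theorem, we use one fact about his invariant: $i(M)$ is the image of the symmetric signature $\sigma^*(M)\in L^n(\mathbb Z[\pi_1M])$ under the homomorphism that forgets the symmetry of the duality. See [Q], [R1, Chapters 28–29] and [MTW, §2.2]. The symmetric signature is a bordism invariant over $B\pi_1M$. We use none of the assertions in [R1] about twisted doubles.

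The idea is to find a nonzero bordism class over a hyperbolic group that is killed by multiplication with $\mathbb{CP}^2$.

Consider the Atiyah–Hirzebruch spectral sequence for oriented bordism, localized at 3. Its coefficients are concentrated in degrees divisible by 4, and $\Omega_4$ is generated by $\mathbb{CP}^2$. The first differential from the bottom row is a natural, stable operation
$$d^5\colon H_p(-;\mathbb Z_{(3)})\longrightarrow H_{p-5}(-;\mathbb Z_{(3)})\otimes\Omega_4 .$$
Its values are torsion, because the spectral sequence degenerates rationally.

**The group.** Thom found a class in $H_7(\mathbb Z/3\times\mathbb Z/3;\mathbb Z)$ that is not represented by an oriented manifold [Th]. This class is 3-torsion, and $d^5$ is the only possible differential on it. So $d^5$ is nonzero on it. The double suspension of a finite 7-skeleton is therefore, up to homotopy, a finite simplicial complex $Z$ on which $d^5\colon H_9\to H_4\otimes\Omega_4$ is nonzero.

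Strict hyperbolization [CD, Theorem 7.6] gives a finite locally CAT$(-1)$ complex $K$ and a map $K\to Z$ that is surjective on homology. By naturality, $d^5$ is nonzero on $H_9$ of some component of $K$. That component is $BG$ for a torsion-free hyperbolic group $G$. We obtain a nonzero class $\alpha\in H_4(G;\mathbb Z)$ of 3-power order such that $\alpha\otimes[\mathbb{CP}^2]$ is in the image of $d^5$.

**The manifold.** Put
$$x=(0,\alpha)\in\mathbb Z\oplus H_4(G;\mathbb Z)\cong\Omega_4(BG).$$
This element has 3-power order. By 0- and 1-surgeries, represent it by a map $X\to BG$, with $X$ connected, that is an isomorphism on $\pi_1$.

We claim that $x\cdot[\mathbb{CP}^2]=0$ in $\Omega_8(BG)$. Localize at 3. The element has filtration at most 4, and its leading term $\alpha\otimes[\mathbb{CP}^2]$ vanishes in $E^\infty_{4,4}$. The only lower term of total degree 8 is $E^\infty_{0,8}$. So the element comes from the split summand $\Omega_8(\mathrm{pt})_{(3)}$. Its projection to that summand is zero, since $\sigma(X)=0$ means that $X$ bounds. Thus $x\cdot[\mathbb{CP}^2]$ vanishes 3-locally. As it has 3-power order, it vanishes integrally.

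**Part (1).** By the claim, $X\times\mathbb{CP}^2$ bounds over the classifying space of its fundamental group. Its Quinn invariant vanishes, so it is an open book by Quinn's theorem in dimension eight.

The product formula gives $\sigma^*(X)\otimes\sigma^*(\mathbb{CP}^2)=0$. The map
$$-\otimes\sigma^*(\mathbb{CP}^2)\colon L^4(\mathbb ZG)\to L^8(\mathbb ZG)$$
is an isomorphism after inverting 2. Indeed, symmetric and quadratic $L$-groups then agree, and this map is the periodicity isomorphism of the latter [R2]. The same holds with simple decorations. So $\sigma^*(X)$ has 2-power order. It also has 3-power order, because $x$ does. Hence $\sigma^*(X)=0$ and $i(X)=0$.

Since $\alpha$ is torsion, Gromov's mapping theorem [Gr] gives $\|X\|=0$.

**Part (2).** Suppose an open book had a degree one map to $X$. By the first paragraph of §5, so would a closed mapping torus. Then $0\ne\alpha\in\mathcal T(G)$, contradicting Theorem C(2). ∎

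## 7. Proof of Theorem E

Let $k$ be a real quadratic field, and let $\Gamma\subset SL_2(\mathcal O_k)$ be torsion-free of finite index. Let $Y$ be the compact core of $\Gamma\backslash(\mathbb H^2\times\mathbb H^2)$. It is aspherical. Its boundary components are aspherical and $\pi_1$-injective, with solvable fundamental groups. So the double $D=Y\cup\overline Y$ is aspherical, and $\sigma(D)=0$.

The relative simplicial volume $\|Y,\partial Y\|$ is positive [LöS, KK]. Simplicial volume is additive under gluing along $\pi_1$-injective boundaries with amenable groups [Gr, B+]. Hence $\|D\|=2\|Y,\partial Y\|>0$.

We will show that a flat bundle on $D$ is essentially the same on both halves, so that their contributions to the signature cancel. Put $\mathbf G=SL_2(\mathbb R)\times SL_2(\mathbb R)$, and let $U\cong\mathbb R^2$ be its upper unipotent subgroup.

**Lemma 7.1.** *Two algebraic representations $\mathbf G\to O(p,q)$ that agree on $U$ are conjugate in $O(p,q)$.*

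*Proof.* The irreducible representations $V_{a,b}=\mathrm{Sym}^a\mathbb R^2\otimes\mathrm{Sym}^b\mathbb R^2$ of $\mathbf G$ are absolutely irreducible and self-dual. Fix a nonzero invariant bilinear form on each. An orthogonal representation is then an orthogonal sum $\bigoplus V_{a,b}\otimes M_{a,b}$. It is determined up to isometry by the induced bilinear forms $m_{a,b}$ on the multiplicity spaces $M_{a,b}$. We recover these forms from the action of $U$.

Let $N_1,N_2$ be the commuting skew-adjoint nilpotent operators that generate this action. On $\ker N_1^{a+1}\cap\ker N_2^{b+1}$ consider the form
$$(v,w)\longmapsto\langle v,N_1^aN_2^bw\rangle .$$
We compute it on each summand $V_{c,d}\otimes M_{c,d}$.

- If $c<a$ or $d<b$, it vanishes because $N_1^aN_2^b=0$.
- If $c>a$, then $\ker N_1^{a+1}\subset\operatorname{im}N_1$. Writing $v=N_1v'$, the value is $-\langle v',N_1^{a+1}N_2^bw\rangle=0$. The case $d>b$ is the same.
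- If $(c,d)=(a,b)$, the form modulo its radical is a fixed nonzero multiple of $m_{a,b}$.

So $N_1$, $N_2$ and the ambient form determine each $m_{a,b}$ up to isometry. ∎

**Lemma 7.2.** *For every homomorphism $\rho\colon\pi_1D\to O(p,q)$ and every class $\kappa\in H^4(BO(p,q);\mathbb R)$, we have $\langle\rho^*\kappa,[D]\rangle=0$.*

*Proof.* Place the base point in the boundary component of the cusp $\infty$. The restrictions $\rho_1,\rho_2\colon\Gamma\to O(p,q)$ to the two halves agree on the lattice $\Gamma\cap U$ of $U$.

By Serre's rigidity theorem [Se], every finite-dimensional real representation of $\Gamma$ agrees on a finite-index subgroup with an algebraic representation of $\mathbf G$. Choose such representations $r_1,r_2$ for $\rho_1,\rho_2$, with a common finite-index subgroup $\Gamma_0$. Since $\Gamma_0$ is Zariski dense in $\mathbf G$, both $r_j$ take values in $O(p,q)$. Since $\Gamma_0\cap U$ is Zariski dense in $U$, they agree on $U$. By Lemma 7.1, $\rho_1|_{\Gamma_0}$ and $\rho_2|_{\Gamma_0}$ are conjugate in $O(p,q)$.

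By Gromov's theorem [Gr, §1.3], the flat characteristic class $\kappa$ comes from a bounded class $\kappa_b\in H_b^4(O(p,q)^\delta;\mathbb R)$. Conjugation acts trivially on bounded cohomology, and restriction to a finite-index subgroup is injective. Hence
$$\rho_1^*\kappa_b=\rho_2^*\kappa_b\quad\text{in }H^4_b(\Gamma)=H_b^4(Y).$$

The components of $\partial Y$ have amenable fundamental groups, so $H_b^4(Y,\partial Y)\cong H_b^4(Y)$ and $H_b^4(D,\partial Y)\cong H_b^4(D)$. Using these identifications,
$$\langle\rho^*\kappa,[D]\rangle=\langle\rho_1^*\kappa_b,[Y,\partial Y]\rangle-\langle\rho_2^*\kappa_b,[Y,\partial Y]\rangle=0.\qquad∎$$

Now let $F\to E\to D$ be a bundle of closed oriented manifolds. If $\dim F$ is not divisible by 4, then $\sigma(E)=0$ by definition. Otherwise the middle cohomology of the fibres is a flat $O(p,q)$-bundle. Split it into definite subbundles $W_+\oplus W_-$. Atiyah's formula [At] reads
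$$\sigma(E)=\big\langle\mathrm{ch}(W_+-W_-)\cdot\widetilde{\mathcal L}(D),[D]\big\rangle ,$$
where $\widetilde{\mathcal L}$ is a series in the Pontryagin classes. Since $p_1[D]=3\sigma(D)=0$, the right side is a multiple of $\langle\mathrm{ch}_2(W_+-W_-),[D]\rangle$. This is zero by Lemma 7.2. ∎

## References

- [ADH] B. Ammann, M. Dahl, E. Humbert, *Smooth Yamabe invariant and surgery*, J. Differential Geom. 94 (2013).
- [At] M. Atiyah, *The signature of fibre-bundles*, in Global Analysis, Univ. Tokyo Press, 1969.
- [Ba] R. İ. Baykur, *Small exotic 4-manifolds with signature zero*, arXiv:2611.39081.
- [BCMM] G. Bargagnati, A. Casali, F. Milizia, M. Moraschini, *Minimal volume entropy of mapping tori over 3-manifolds*, arXiv:2509.17851.
- [BN] M. Bucher, C. Neofytidis, *The simplicial volume of mapping tori of 3-manifolds*, Math. Ann. 376 (2020).
- [BO] M. Boileau, J.-P. Otal, *Scindements de Heegaard et groupe des homéotopies des petites variétés de Seifert*, Invent. Math. 106 (1991).
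- [B+] M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, *Isometric embeddings in bounded cohomology*, J. Topol. Anal. 6 (2014).
- [CD] R. Charney, M. Davis, *Strict hyperbolization*, Topology 34 (1995).
- [GMT] D. Gabai, R. Meyerhoff, N. Thurston, *Homotopy hyperbolic 3-manifolds are hyperbolic*, Ann. of Math. 157 (2003).
- [Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).
- [Ha] A. Hatcher, *Notes on basic 3-manifold topology*.
- [Hs] C.-S. Hsueh, *Kirby diagrams of 4-dimensional open books*, arXiv:2306.16942.
- [Ja] W. Jaco, *Lectures on three-manifold topology*, CBMS 43, 1980.
- [Ka] T. Kastenholz, *Simplicial volume of open books in dimension 4*, arXiv:2504.10975.
- [KK] S. Kim, T. Kuessner, *Simplicial volume of compact manifolds with amenable boundary*, J. Topol. Anal. 7 (2015).
- [Ko] D. Kotschick, *Doubles without open book decompositions from higher signatures*, arXiv preprint, October 2025.
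- [Kr] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).
- [KS] M. Kegel, F. Schmäschke, *Trisecting a 4-dimensional book into three chapters*, arXiv:2304.12250.
- [Le] C. LeBrun, *Kodaira dimension and the Yamabe problem*, Comm. Anal. Geom. 7 (1999).
- [Liu] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).
- [LöS] C. Löh, R. Sauer, *Simplicial volume of Hilbert modular varieties*, Comment. Math. Helv. 84 (2009).
- [LS] S. Lawande, K. Saha, *4-manifolds and non-existence of open book*, arXiv:2509.14299.
- [Lü] W. Lück, *$L^2$-invariants: theory and applications to geometry and K-theory*, Springer, 2002.
- [LW] W. Lück, M. Weiermann, *On the classifying space of the family of virtually cyclic subgroups*, Pure Appl. Math. Q. 8 (2012).
- [Mc] D. McCullough, *Isometries of elliptic 3-manifolds*, J. London Math. Soc. 65 (2002).
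- [MT] B. Moishezon, M. Teicher, *Simply-connected algebraic surfaces of positive index*, Invent. Math. 89 (1987).
- [MTW] F. Manin, B. Tshishiku, S. Weinberger, *Morse complexity of homology classes*, arXiv:2607.20259.
- [Oe] U. Oertel, *Mapping class groups of compression bodies and 3-manifolds*, arXiv:math/0607444.
- [PP] G. Paternain, J. Petean, *Minimal entropy and collapsing with curvature bounded from below*, Invent. Math. 151 (2003).
- [PY] J. Petean, G. Yun, *Surgery and the Yamabe invariant*, Geom. Funct. Anal. 9 (1999).
- [Q] F. Quinn, *Open book decompositions, and the bordism of automorphisms*, Topology 18 (1979).
- [R1] A. Ranicki, *High-dimensional knot theory*, Springer, 1998.
- [R2] A. Ranicki, *The algebraic theory of surgery I, II*, Proc. London Math. Soc. 40 (1980).
- [Sc] P. Scott, *Homotopy implies isotopy for some Seifert fibre spaces*, Topology 24 (1985).
- [Se] J.-P. Serre, *Le problème des groupes de congruence pour $SL_2$*, Ann. of Math. 92 (1970).
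- [Ta] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994).
- [Th] R. Thom, *Quelques propriétés globales des variétés différentiables*, Comment. Math. Helv. 28 (1954).
- [Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
- [Wi] H. E. Winkelnkemper, *Manifolds as open books*, Bull. Amer. Math. Soc. 79 (1973).
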